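\documentclass[fontsize=11pt,a4paper,DIV=17]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{problem}{Problem}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Nsix}{\mathcal{N}_6^\Delta}

\title{Arrangements of Pseudocircles and Pseudospheres:\\ On Flips and Simplicial Cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In arrangements of circles or spheres, cells that can be flipped are found by moving the underlying planes. We study how much of this remains true for topological arrangements.

Our main result is a simple arrangement of 48 pseudospheres in $S^{16}$ without a simplicial cell. More generally, for all $r\ge20$ and $n\ge r+38$ there is a uniform oriented matroid of rank $r$ on $n$ elements without a mutation. Thus the simplex conjecture of Las Vergnas from 1980 fails for uniform oriented matroids, and their flip-graphs have isolated vertices.

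For pseudocircles we settle the two conjectures from Felsner and Scheucher's study of circularizability. We prove that the triangle flip-graph of digon-free intersecting arrangements is connected. We also construct infinitely many minimal digon-free arrangements in which all triangles are NonKrupp, whereas the conjecture predicted only one. No proof uses a computer.
\end{abstract}

\section{Introduction}

An \emph{arrangement of pseudocircles} is a finite family of simple closed curves on the sphere in which two curves that meet do so in exactly two points, and cross there. All our arrangements are \emph{simple}: no point lies on three curves. They are considered up to homeomorphisms of the sphere. A cell with two sides is a \emph{digon}, and a cell with three sides is a \emph{triangle}. We follow the terminology of Felsner and Scheucher~\cite{FS} and call an arrangement
\begin{description}
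\item[\emph{intersecting},] if every two of its curves cross;
\item[\emph{digon-free},] if none of its cells is a digon;
\item[\emph{circularizable},] if it is isomorphic to an arrangement of circles.
\end{description}
Three pairwise crossing pseudocircles form a \emph{Krupp} if each of them separates the two crossings of the others, and a \emph{NonKrupp} otherwise. A triangle is called Krupp or NonKrupp according to the three curves that bound it. If all triples are Krupp, we have an arrangement of \emph{great-pseudocircles}. These arrangements are the double covers of projective arrangements of pseudolines. A \emph{flip} of a triangle moves one of its three curves over the opposite vertex.

One dimension after another, great-pseudocircles generalize to \emph{pseudospheres}. These are topological equators in $S^{r-1}$ that intersect in the way great spheres do; see~\cite[Chapter~5]{OM} for the definition. By the theorem of Folkman and Lawrence, simple arrangements of pseudospheres in $S^{r-1}$ represent the uniform oriented matroids of rank~$r$. A cell is \emph{simplicial} if it has exactly $r$ facets. A pair of antipodal simplicial cells can be flipped, and such a flip is called a \emph{mutation}.

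For round objects, flips come from a deformation: one moves the planes that carry the circles or spheres and watches the first cell collapse. Shannon~\cite{Sh} proved that $n$ great spheres in general position have at least $n$ pairs of simplicial cells. Felsner and Scheucher~\cite{FS} used moving planes to prove their Great-Circle Theorem, to connect all digon-free intersecting arrangements of circles by flips, and to certify non-circularizability. Without planes, three questions arise.

\emph{Is there always a flip?} For great-pseudocircles there is, by Levi's theorem~\cite{Le}. Las Vergnas~\cite{LV} conjectured that every oriented matroid has a simplicial cell. Cordovil and Las Vergnas conjectured that the flip-graph of the uniform oriented matroids of given rank and size is connected, see~\cite{RS}. For rank~3 this is Ringel's theorem~\cite{Ri}. Shannon's bound is known to fail for pseudospheres~\cite{RS}. Richter-Gebert~\cite{RG}, and later Bokowski and Rohlfs~\cite{BR}, found arrangements of rank~4 in which one element bounds no simplicial cell. Liu~\cite{Liu} found a disconnected flip-graph of zonotopal tilings.

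We also recall a 2026 announcement by Gu and Knauer~\cite{GK} of a non-uniform oriented matroid of rank~7 on 24 elements without simplicial cells, and of a disconnected flip-graph. We could not consult that work and cite it from memory. Nothing below depends on it, but its construction may be related to our twelve-element blocks. We claim no priority for the non-uniform statement or for disconnectedness. Perturbing a degenerate arrangement creates new cells, which may be simplices, so the uniform case is a separate problem. We know of no earlier simple arrangement without a simplicial cell.

\emph{Do flips connect the digon-free arrangements?} Felsner and Scheucher~\cite[Conjecture~2]{FS} conjectured that intersecting arrangements of $n$ pseudocircles are connected by triangle flips, and that the same holds within the digon-free class. Alves Radtke et al.~\cite{AR} proved the first assertion. Their flip sequences are allowed to create digons.

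\emph{Which arrangements does the deformation rule out?} A connected digon-free arrangement in which every triangle is NonKrupp is not circularizable~\cite{FS}. One such arrangement has six pseudocircles and is denoted $\Nsix$. It was conjectured in~\cite[Conjecture~1]{FS} that every other one contains~$\Nsix$.

\section{Overview}

Section~\ref{sec:prelim} collects the tools. In Section~\ref{sec:spheres} we answer the first question.

\begin{theorem}\label{thm:main}
There is a simple arrangement of $48$ pseudospheres in $S^{16}$ without a simplicial cell. More generally, for every $r\ge20$ and every $n\ge r+38$ there is a uniform oriented matroid of rank $r$ on $n$ elements without a mutation.
\end{theorem}

Such an arrangement is an isolated vertex of its flip-graph. The proof starts with a six-element object that violates the eight-point incidence theorem of~\cite{FS}. From it we build \emph{blocks} that forbid every mutation using exactly three of their elements. We then place the blocks along the moment curve so that every possible mutation would have to use exactly three elements of some block.

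In Section~\ref{sec:flips} we show that pseudocircles behave in the opposite way.

\begin{theorem}\label{thm:safe}
Every intersecting arrangement of $n\ge3$ pseudocircles can be transformed into an arrangement of great-pseudocircles by triangle flips none of which creates a digon.
\end{theorem}

\begin{corollary}\label{cor:connected}
For all $n\ge3$ and $k\ge0$, the triangle flip-graph on the intersecting arrangements of $n$ pseudocircles with at most $k$ digons is connected.
\end{corollary}

The case $k=0$ proves the remaining part of Conjecture~2 of~\cite{FS}. Section~\ref{sec:nonkrupp} deals with the third question.

\begin{theorem}\label{thm:minimal}
For every $n\ge4$ there is a digon-free intersecting arrangement $\cT_n$ of $3n$ pseudocircles in which every triangle is NonKrupp, and in which every proper subarrangement of at least two pseudocircles has a digon or a Krupp triangle.
\end{theorem}

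In particular $\cT_n$ does not contain $\Nsix$. Hence Conjecture~1 of~\cite{FS} is false, and it stays false if $\Nsix$ is replaced by any finite list of arrangements that satisfy its hypothesis.

\section{Preliminaries: Basic Properties and Tools}\label{sec:prelim}

\subsection{Chirotopes and Mutations}

Let $E$ be a finite linearly ordered set. We write $Sab$ for $S\cup\{a,b\}$, and so on. A \emph{chirotope} of rank $r$ is a map $\chi$ from the $r$-subsets of $E$ to $\{+1,-1\}$ such that, for every $(r-2)$-set $S$ and all $a<b<c<d$ outside $S$,
\begin{equation}\label{GP}
\chi(Sab)\chi(Scd),\quad -\chi(Sac)\chi(Sbd),\quad \chi(Sad)\chi(Sbc)\qquad\text{are not all equal.}\tag{GP}
\end{equation}
An $r$-set $B$ is a \emph{mutation} of $\chi$ if changing the sign $\chi(B)$ alone yields another chirotope. We use two standard results.

\begin{fact}[{\cite[Section~3.6 and Chapter~5]{OM}, \cite{RS}}]\label{fact:OM}
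The chirotopes defined above are exactly those of the uniform oriented matroids, so each is represented by a simple arrangement of $|E|$ pseudospheres in $S^{r-1}$. An $r$-set is a mutation if and only if its pseudospheres are the facets of a simplicial cell.
\end{fact}

\subsection{Flags}

A \emph{flag} on $E$ is a map $\varphi$ from \emph{all} subsets of $E$ to $\{+1,-1\}$ such that, for every set $S$ and all $a<b<c$ outside $S$,
\begin{equation}\label{F}
\varphi(Sa)\varphi(Sbc),\quad -\varphi(Sb)\varphi(Sac),\quad \varphi(Sc)\varphi(Sab)\qquad\text{are not all equal.}\tag{F}
\end{equation}
The constant map $1$ is a flag. For a square matrix with columns indexed by $E$, let $\Delta(A)$ be the minor formed by the columns in $A$ and the first $|A|$ rows, with $\Delta(\emptyset)=1$. These minors satisfy
\begin{equation}\label{eq:minors}
\Delta(Sa)\Delta(Sbc)-\Delta(Sb)\Delta(Sac)+\Delta(Sc)\Delta(Sab)=0 .
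\end{equation}
So their signs form a flag if none of them vanishes.

Every sign map $\varphi$ on the subsets of $E$ defines a digraph $D_k(\varphi)$ on the $k$-subsets. For $|S|=k-1$ and $a<b$ outside $S$, put
\[
t_S(a,b)=\varphi(S)\,\varphi(Sa)\,\varphi(Sb)\,\varphi(Sab).
\]
Draw the arc $Sa\to Sb$ if $t_S(a,b)=+1$, and the arc $Sb\to Sa$ otherwise. Changing the sign of a $k$-set $A$ reverses the arcs at $A$ and no other arc of $D_k(\varphi)$. We call $A$ \emph{locked} if it has both an incoming and an outgoing arc.

\begin{lemma}\label{lem:flags}
Let $\varphi$ be a flag and $A\subseteq E$.
\begin{enumerate}
\item[(i)] The restriction of $\varphi$ to the $k$-subsets satisfies \eqref{GP}.
\item[(ii)] If $A$ is a source, then changing $\varphi(A)$ yields a flag.
\item[(iii)] If $A$ is locked, then changing $\varphi(A)$ violates an instance of \eqref{F}.
\end{enumerate}
\end{lemma}

\begin{proof}
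For any sign map, multiplying the three terms of \eqref{F} by $\varphi(S)\varphi(Sa)\varphi(Sb)\varphi(Sc)$ gives
\[
t_S(b,c),\quad -t_S(a,c),\quad t_S(a,b).
\]
Multiplying them by $\varphi(Sab)\varphi(Sac)\varphi(Sbc)\varphi(Sabc)$ gives
\[
t_{Sa}(b,c),\quad -t_{Sb}(a,c),\quad t_{Sc}(a,b).
\]
Hence this instance of \eqref{F} fails if and only if $Sa,Sb,Sc$ form a directed 3-cycle, and also if and only if $Sab,Sac,Sbc$ do.

(i) For fixed $S$ the tournament on the sets $Sx$ is therefore transitive. So there are reals $p_x$ with $t_S(x,y)=\operatorname{sign}(p_y-p_x)$ for $x<y$. Up to a common factor, the terms of \eqref{GP} are the signs of the three summands in
\[
(p_b-p_a)(p_d-p_c)-(p_c-p_a)(p_d-p_b)+(p_d-p_a)(p_c-p_b)=0 .
\]

(ii) After the change, $A$ is a sink and lies on no directed 3-cycle. Instances of \eqref{F} that do not involve $A$ are unaffected.

(iii) Let $A-x+y$ be an in-neighbor and $A-x'+y'$ an out-neighbor of $A$. If $x\ne x'$ and $y\ne y'$, then $A-x+y'$ can replace one of them. So we may assume that $x=x'$ or $y=y'$. Together with $A$, the two neighbors then form a triple of one of the two kinds above. This triple is acyclic with $A$ in the middle, so reversing the two arcs at $A$ makes it cyclic.
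\end{proof}

\subsection{Lenses, Diamonds, and Sweeps}\label{ssec:lenses}

Consider an intersecting arrangement of at least three pseudocircles. When a triangle is flipped, the three cells that share an edge with it lose a side, and the three cells opposite to it at its vertices gain a side. A cell that shares an edge with a triangle is never a digon. We call a flip \emph{safe} if the triangle shares no edge with another triangle. A safe flip creates no digon.

Two pseudocircles cut the sphere into four closed discs, their \emph{lenses}. A lens has two \emph{sides} and two \emph{tips}. Two lenses of the same pair are \emph{opposite} if they share no side. The components in which the other pseudocircles meet a lens are its \emph{strands}. A lens is \emph{clean} if every strand joins its two sides.

A strand with both ends on one side cuts off a smaller lens, so every inclusion-minimal lens is clean. Two triangles that share an edge form a clean lens with a single strand. We call such a lens a \emph{diamond}.

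\begin{fact}\label{fact:opposite}
The lens opposite to a clean lens is clean.
\end{fact}

Indeed, a third pseudocircle meets the two given ones either alternately or in the cyclic pattern $1,1,2,2$. In the first case each of its four pieces joins two different sides. In the second case exactly two pieces do not, and they lie in opposite lenses.

The next fact is a consequence of the sweeping lemma of Snoeyink and Hershberger~\cite{SH}. A direct proof is given in~\cite[Section~2]{AR}.

\begin{fact}\label{fact:sweep}
In a clean lens with sides $L$ and $R$, the side $L$ can be swept towards $R$ by triangle flips until no vertex is left in the interior of the lens.
\end{fact}

Thus a clean lens is a wiring diagram. Number the strands from left to right along $L$, and record the sweep as a word in the letters $s_i$, where $s_i$ means that the strands currently in positions $i$ and $i+1$ cross. Every strand, directed from $L$ to $R$, meets its crossings in the order of the word.

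Exchanging adjacent letters $s_i,s_j$ with $|i-j|\ge2$, a \emph{commutation}, gives another word for the same lens. A factor $s_is_{i\pm1}s_i$ is a triangle inside the lens, and flipping it is the \emph{braid move} to $s_{i\pm1}s_is_{i\pm1}$. The first letter gives a triangle with an edge on $L$, and the last letter gives one with an edge on~$R$.

A word is \emph{reduced} if no two strands cross twice in it. Any two reduced words for the same permutation are related by commutations and braid moves~\cite[Theorem~3.3.1]{BB}. If two initially adjacent strands cross in a reduced word, then some reduced word for the same permutation begins with their crossing.

\section{Arrangements of Pseudospheres without Simplicial Cells}\label{sec:spheres}

In this section we prove Theorem~\ref{thm:main}.

\subsection{Blocks}

\begin{lemma}\label{lem:six}
There is a flag $\varphi$ on $\{1,\dots,6\}$ such that $D_3(\varphi)$ has no source.
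\end{lemma}

\begin{proof}
Take a $6\times6$ matrix whose first four rows are
\[
\begin{pmatrix}
1&1&1&1&1&1\\
-1&-1&0&0&1&1\\
1&2&0&-1&1&2\\
1&1&0&0&1&1
\end{pmatrix}
\]
and whose last two rows are generic. The columns displayed have the form $(1,p,z,p^2)$. They come in three pairs $12$, $34$, $56$, and the two columns of a pair differ only in~$z$.

We determine the vanishing minors $\Delta(A)$.
\begin{itemize}
\item No minor of size 1 vanishes, and one of size 2 vanishes exactly if $A$ is a pair.
\item A minor of size 3 that contains a pair is nonzero. One with a column from each pair equals $z-2z'+z''\ge2$, where $z,z',z''$ are the entries in the third row.
\item Every 4-set contains a pair. Subtracting its two columns reduces the minor, up to sign, to a Vandermonde determinant in three values of $p$. So it vanishes exactly if $A$ is a union of two pairs.
\item Every 5-set contains a 4-set with nonzero minor. By genericity, no minor of size 5 or 6 vanishes.
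\end{itemize}
Hence the vanishing minors belong to the six \emph{special} sets $12$, $34$, $56$, $1234$, $1256$, $3456$.

Let $\varphi(A)=\operatorname{sign}\Delta(A)$ for all other sets, and give the special sets arbitrary signs. An instance of \eqref{F} involves at most one special set. By \eqref{eq:minors}, two terms that involve no special set have opposite signs. So $\varphi$ is a flag for every choice of the six signs.

Consider the hexagon
\[
125,\quad 123,\quad 134,\quad 345,\quad 356,\quad 156
\]
in $D_3(\varphi)$. The direction of each of its edges depends on the sign of exactly one special set. In order, these sets are $12$, $1234$, $34$, $3456$, $56$, $1256$. Choose the signs so that the hexagon is a directed cycle.

Now, as long as $D_3(\varphi)$ has a source, change its sign. By Lemma~\ref{lem:flags}(ii) we keep a flag. No vertex of the hexagon is ever changed, because the hexagon remains a directed cycle. A changed vertex becomes a sink, so it can be changed again only after all its neighbors have been changed. Hence a vertex at distance $d$ from the hexagon is changed at most $d$ times. The underlying graph is connected, so the process stops.
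\end{proof}

The directed hexagon is the classical cycle of the non-Euclidean oriented matroid programs of Fukuda and Mandel, see~\cite[Chapter~10]{OM}. It can also be read in the terms of~\cite{FS}. Add the unit vectors $e_3,e_4$ as a fourth pair of columns to the displayed matrix. The special minors then say that any two of the four pairs are coplanar in projective 3-space. For points in sufficiently general position, five of these coplanarities force the sixth. For flags, all six can be perturbed independently.

\begin{lemma}[Block Lemma]\label{lem:block}
For every $g\ge12$ there is a flag on $g$ elements in which every $3$-set is locked.
\end{lemma}

\begin{proof}
Split the ground set into consecutive parts $X<Y<Z$ with $|X|=|Z|=6$. Let $\varphi_X$ be the flag of Lemma~\ref{lem:six} on $X$. Let $\varphi_Z$ be a copy of it on $Z$, multiplied by $(-1)^{\lfloor |A|/2\rfloor}$. This factor preserves \eqref{F} and reverses every arc, so $D_3(\varphi_Z)$ has no sink. Put
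\[
\varphi(A)=\varphi_X(A\cap X)\,\varphi_Z(A\cap Z).
\]

If $a,b,c$ lie in one part, then \eqref{F} is inherited from that part. Otherwise $\varphi(Sb)\varphi(Sac)$ equals $\varphi(Sa)\varphi(Sbc)$ or $\varphi(Sc)\varphi(Sab)$. So $\varphi$ is a flag.

If $a<b$ lie in different parts, then $t_S(a,b)=+1$. Hence a 3-set not contained in $X$ has an in-neighbor, obtained by exchanging one of its elements outside $X$ for an element of $X$. A 3-set contained in $X$ has an in-neighbor by Lemma~\ref{lem:six}. The same argument with $Z$ gives an out-neighbor.
\end{proof}

\subsection{Placing the Blocks on the Moment Curve}

Let $E$ consist of consecutive parts $E_1<\dots<E_m$ with $|E_i|=g_i$, and let $\varphi_i$ be a flag on $E_i$. Choose pairwise distinct reals $p_{i,j}$ for $1\le i\le m$ and $1\le j\le g_i$. We regard them as points of the circle $\mathbb R\cup\{\infty\}$.

The \emph{type} of an $r$-set $B\subseteq E$ is $k(B)=(k_1,\dots,k_m)$, where $k_i=|B\cap E_i|$. For a type $k$, let $\sigma(k)$ be the sign of the Vandermonde determinant of the sequence
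\[
p_{1,1},\dots,p_{1,k_1},\ \ p_{2,1},\dots,p_{2,k_2},\ \ \dots,\ \ p_{m,1},\dots,p_{m,k_m}.
\]
Define
\begin{equation}\label{eq:chi}
\chi(B)=\sigma(k(B))\prod_{i=1}^m\varphi_i(B\cap E_i).
\end{equation}
If the flags come from matrices, this describes $m$ clusters of vectors of very different lengths, in the spirit of the unions of Lawrence and Weinberg~\cite{LW}. The next lemma holds for arbitrary flags.

\begin{lemma}[Substitution Lemma]\label{lem:subst}
The map $\chi$ is a chirotope. An $r$-set $B$ of type $k$ is not a mutation in either of the following cases.
\begin{enumerate}
\item[(a)] For some $i$, the set $B\cap E_i$ is locked in $\varphi_i$, and $E\setminus E_i$ contains both an element of $B$ and an element not in $B$.
\item[(b)] There are four distinct indices $i,j,u,v$ with $k_i,k_j>0$, $k_u<g_u$ and $k_v<g_v$, such that the points $p_{i,k_i},p_{j,k_j}$ separate the points $p_{u,k_u+1},p_{v,k_v+1}$ on the circle.
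\end{enumerate}
\end{lemma}

\begin{proof}
Consider an instance $S$, $a<b<c<d$ of \eqref{GP}, and write $S_i=S\cap E_i$. There are four cases.

\emph{Case 1: all four elements lie in $E_i$.} The three terms are those of \eqref{GP} for $\varphi_i$ and $S_i$. Lemma~\ref{lem:flags}(i) applies.

\emph{Case 2: exactly three elements lie in $E_i$.} These are $a,b,c$ or $b,c,d$. Each term involves the same two types, and the same two sets in every other part. So, up to a common factor, the terms are those of \eqref{F} for $\varphi_i$, the set $S_i$ and the three elements.

\emph{Case 3: some part contains exactly two of the elements.} These two are consecutive among $a,b,c,d$. Two of the three products put them into different sets, and these two products are equal by \eqref{eq:chi}. One of them is $\chi(Sac)\chi(Sbd)$, which carries the minus sign. So two terms of \eqref{GP} differ.

\emph{Case 4: the elements lie in four different parts.} The flags contribute the same factor to all three terms. What remains are the signs of the three summands of a Grassmann--Pl\"ucker relation for the vectors $(1,p,\dots,p^{r-1})$. Its common points are the $p_{i,j}$ with $j\le|S_i|$, and its four varying points are the $p_{i,|S_i|+1}$ of the four parts. The summands are nonzero and add up to zero, so their signs are not all equal.

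Hence $\chi$ is a chirotope. For (b) we need to know which sign in Case~4 differs from the other two. Let the four varying points be $q_1<q_2<q_3<q_4$. Up to a common factor, the absolute values of the summands are the three products in
\[
(q_3-q_1)(q_4-q_2)=(q_2-q_1)(q_4-q_3)+(q_4-q_1)(q_3-q_2).
\]
So the exceptional term is the one whose two pairs separate each other on the circle.

(a) Let $A=B\cap E_i$. By Lemma~\ref{lem:flags}(iii), changing $\varphi_i(A)$ violates an instance $S_i$, $a,b,c$ of \eqref{F}. If $A$ is one of $S_ia,S_ib,S_ic$, choose $e\in B\setminus E_i$. If $A$ is one of $S_iab,S_iac,S_ibc$, choose $e\notin B\cup E_i$. In both cases let $S=S_i\cup\bigl((B\setminus E_i)-e\bigr)$. The instance of \eqref{GP} given by $S$ and $a,b,c,e$ belongs to Case~2, and $B$ occurs in the term that corresponds to the one containing $A$. Changing $\chi(B)$ therefore violates it.

(b) Choose $x\in B\cap E_i$, $x'\in B\cap E_j$, $y\in E_u\setminus B$ and $y'\in E_v\setminus B$. The instance given by $S=B-x-x'$ and these four elements belongs to Case~4. By assumption, $B$ occurs in its exceptional term. Changing $\chi(B)$ makes all three terms equal.
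\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proposition}\label{prop:free}
Let $m\ge4$ and $n=g_1+\dots+g_m$, where $12\le g_i\le g$ for all $i$. If $r>g+4$ and $n-r>3g-8$, then there is a chirotope of rank $r$ on $n$ elements without a mutation.
\end{proposition}

\begin{proof}
Let $\varphi_i$ be a block on $g_i$ elements as in Lemma~\ref{lem:block}. Split the points of the $i$-th block into its \emph{head} $H_i=\{p_{i,1},p_{i,2},p_{i,3}\}$ and its \emph{tail} $T_i=\{p_{i,4},\dots,p_{i,g_i}\}$. Place these $2m$ sets on disjoint arcs of the circle, in the cyclic order
\[
H_1,\ T_m,\ H_2,\ T_1,\ H_3,\ T_2,\ \dots,\ H_m,\ T_{m-1}.
\]
Thus $T_i$ directly follows $H_{i+1}$, with indices modulo $m$. Define $\chi$ by \eqref{eq:chi}, and suppose that $B$ is a mutation of type~$k$.

Since $r>3$ and $n-r>g$, Lemma~\ref{lem:subst}(a) shows that $k_i\ne3$ for all $i$. Call block $i$ \emph{light} if $k_i\le2$, and \emph{heavy} if $k_i\ge4$. The \emph{site} of a light block is its head, and the site of a heavy block is its tail. The points $p_{i,k_i}$ and $p_{i,k_i+1}$, as far as they exist, both lie in the site of block $i$.

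Say that a block \emph{can give} if $k_i>0$, that it \emph{can take} if $k_i<g_i$, and that it is \emph{partial} if it can do both. Every block can give or take. Lemma~\ref{lem:subst}(b) yields:
\begin{equation}\label{star}
\text{no four blocks, in the cyclic order of their sites, can alternately give and take.}\tag{$*$}
\end{equation}

Three partial blocks together with any fourth block would contradict \eqref{star}. So at most two blocks are partial. If at most one block were heavy, we would get $r\le g+2\cdot2$. If at most one block were light, we would get $n-r\le g+2(g-4)$. Hence at least two blocks are heavy and at least two are light.

The light sites cut the circle into at least two gaps. Heavy blocks can give and light blocks can take, so by \eqref{star} all heavy sites lie in the same gap. Choose a heavy block $i$ such that block $i+1$ is light. Its site $T_i$ lies in the gap that follows $H_{i+1}$.

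If block $i-1$ is heavy, then its site $T_{i-1}$ lies in the gap that precedes $H_{i+1}$, which is a different gap. If block $i-1$ is light, then there is a second heavy block $j\ne i$ such that block $j+1$ is light. Its site lies in the gap that follows $H_{j+1}$, again a different gap. Both cases are contradictory.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Four blocks of size $g=12$ give $n=48$, and $r=17$ satisfies the hypotheses of Proposition~\ref{prop:free}. If $r\ge20$ and $n\ge r+38$, let $m=\lfloor n/12\rfloor\ge4$. Then $12m\le n\le15m$, so the proposition applies with $g=15$. By Fact~\ref{fact:OM} the corresponding arrangements have no simplicial cell.
\end{proof}

\section{Connectivity of the Digon-free Flip-Graph}\label{sec:flips}

In this section we prove Theorem~\ref{thm:safe} and Corollary~\ref{cor:connected}. We make two pseudocircles parallel, treat them as one, and use induction. The sweep of Fact~\ref{fact:sweep} is not good enough for the first step, because it may pull the only strand out of a diamond. We show that this can be avoided if we may also move the other side of the lens and flip triangles in its interior.

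\subsection{Emptying a Lens Safely}

\begin{lemma}[Safe Sweeping Lemma]\label{lem:safe}
Let $Q$ be a clean lens with an interior vertex. There is a sequence of safe flips of triangles inside $Q$ that keeps the lens clean and decreases the number of its interior vertices.
\end{lemma}

\begin{proof}
Let $L$ and $R$ be the sides of $Q$. Fix a word for $Q$, and let $W$ be the set of all words that can be reached from it by commutations and safe braid moves. These moves change nothing outside $Q$.

Flipping the triangle of a first or last letter moves a vertex out of $Q$ and keeps $Q$ clean. So suppose, for a contradiction, that these flips are unsafe for all words in $W$. The triangle of a first letter cannot share an edge with another triangle inside $Q$, since the resulting diamond would contain a strand with both ends on $L$. Therefore:
\begin{itemize}
\item The crossing given by the first letter of a word in $W$ is a tip of a diamond whose other tip lies beyond $L$.
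\item Likewise, the two strands of a last letter cross again immediately beyond $R$.
\end{itemize}

\emph{Step 1. Some word in $W$ has a reduced prefix $\rho$ with the following two properties.}
\begin{enumerate}
\item[(1)] \emph{Replacing $\rho$ by any reduced word for the same permutation gives a word in $W$.}
\item[(2)] \emph{Two strands $x,y$ cross in $\rho$, at a point $u$, and are adjacent at the end of $\rho$. Continued from there, they meet again at a point $v$ in $Q$ or immediately beyond $R$. On the way they cross nothing, or only $R$, or only one strand $z$ that has crossed neither of them in $\rho$.}
\end{enumerate}

If the words in $W$ are reduced, then $Q$ contains no diamond, so all braid moves are safe. Let $\rho$ be an entire word, and let $x,y$ be the strands of its last letter.

Otherwise let $\ell+1$ be the minimum length of a non-reduced prefix of a word in $W$. Suppose first that no word in $W$ admits an unsafe braid move within its first $\ell$ letters. Take a non-reduced prefix of length $\ell+1$, let $\rho$ be its first $\ell$ letters, and let $x,y$ be the strands of its last letter. Then (1) and (2) hold.

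Now suppose that a word in $W$ admits an unsafe braid move whose last letter is in position $q\le\ell$. Its triangle belongs to a diamond inside $Q$, with sides on two strands $x,y$ and with strand~$z$. Since the first $\ell$ letters are reduced, the triangle contains the earlier tip $u$ of the diamond. The later tip $v$ is the next crossing on both $x$ and $y$. By commutations we can bring $v$ to position $q+1$, and the minimality of $\ell$ gives $q=\ell$.

This argument shows that braid moves within the first $\ell-1$ letters are safe for every word in~$W$. Let $\rho$ be the prefix of length $\ell-2$ of the word at hand, which ends with $u$. Then (1) holds. The next two letters are the crossings of $z$ with $x$ and $y$. They belong to a reduced prefix, so (2) holds as well.

\medskip
\emph{Step 2. The contradiction.}
Say that $x$ starts to the left of $y$. At the end of $\rho$, the strand $y$ is immediately to the left of $x$. Scan the initial order from $x$ to $y$. We find adjacent strands $g,h$, with $g$ to the left of $h$, such that at the end of $\rho$ the order is
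\[
h\le y<x\le g .
\]
Here $g=x$ and $h=y$ are allowed. The strands $g$ and $h$ cross in $\rho$, so by (1) we may assume that their crossing $s$ is the first letter. Then $s$ is a tip of a diamond whose other tip lies beyond $L$. Let $K$ be the lens opposite to this diamond. It is clean by Fact~\ref{fact:opposite}.

The pseudocircles of $g$ and $h$ have no crossing in $Q$ other than $s$. Hence no other strand of these two pseudocircles enters the \emph{wedge} of $Q$ that lies between $h$ and $g$ after $s$. So the wedge is contained in $K$.

Since $\rho$ is reduced, we know how $x$ and $y$ run. If $x\ne g$, then $x$ enters the wedge through $h$ and stays inside until the end of $\rho$. If $y\ne h$, then $y$ enters through $g$ and stays inside. The point $u$ lies in the wedge. Moreover, $g$ crosses $y$ in $\rho$ and $h$ crosses $x$, so a strand $z$ as in (2) is neither $g$ nor $h$. Thus $x$ and $y$ stay in $K$ until they reach $v$. There are three cases.
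\begin{itemize}
\item If $x=g$ and $y=h$, then $v$ is the other tip of the diamond. But that tip lies in the lens adjacent to $Q$ along $L$, whereas $v$ lies in $Q$ or in the lens adjacent along $R$.
\item If exactly one of these equalities holds, say $x=g$, then the part of $y$ from $u$ to $v$ is a strand of $K$ with both ends on one side. But $K$ is clean.
\item If neither holds, then $u$ and $v$ are common points of two strands of $K$. Direct both strands from the side on $h$ to the side on $g$. The one along $x$ meets $u$ before $v$, and the one along $y$ meets $v$ before $u$. This is impossible in the wiring diagram of $K$.\qedhere
\end{itemize}
\end{proof}

\subsection{Twins}

Call two pseudocircles $C,C'$ of $\cA$ \emph{twins} if two of their opposite lenses are clean and have no interior vertex. Then $\cA$ arises from $\cA'=\cA-C'$ by drawing $C'$ next to $C$ and letting it change sides at two points of $C$. We call these points the \emph{switches}. Each switch lies on an edge of $\cA'$.

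Every cell of $\cA'$ corresponds to a cell of $\cA$, which has one more side for each switch on its boundary. The other cells of $\cA$ lie between $C$ and $C'$. Along an edge without a switch there is one quadrangle. Along an edge with a switch there are two triangles, with a digon between them if the edge carries both switches.

A switch can be moved from its edge $e$ to a neighboring edge $e'$ of $C$ by flipping the triangle at that end of $e$. This triangle shares its edges with the two cells of $\cA'$ at $e$, each of which has gained a side, and with a cell along $e'$. Hence:

\begin{fact}\label{fact:switch}
Moving a switch from $e$ to $e'$ is safe if $e$ bounds no digon of $\cA'$ and $e'$ carries no switch.
\end{fact}

\begin{lemma}[Lifting Lemma]\label{lem:lift}
Let $\cA'$ have at least three pseudocircles. Every safe flip in $\cA'$ can be carried out by safe flips in $\cA$ after which $C$ and $C'$ are twins again.
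\end{lemma}

\begin{proof}
Let $t$ be the triangle to be flipped. Its three neighbors across edges have at least four sides in $\cA'$, and hence also in $\cA$. If $t$ has no edge on $C$, we simply flip it.

Suppose that $t$ has an edge $e$ on $C$. This edge bounds no digon, and it has two distinct neighbors on $C$. By Fact~\ref{fact:switch} we can safely move the switches off $e$. A single switch goes to a neighbor without a switch, and two switches go in opposite directions.

Now $t$ is a triangle of $\cA$. Its neighbor across $e$ is the quadrangle between the twins, so its flip is safe. The flip turns this quadrangle into a triangle $t'$. One neighbor of $t'$ is the cell of $\cA'$ across~$e$. The other two lie between the twins; they had at least three sides and have just gained one. So the flip of $t'$ is safe as well. After the two flips, both twins have passed over the vertex of $t$ opposite to~$e$.
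\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:safe}]
We show by induction on $n$ that safe flips suffice. For $n=3$, flipping one of the two triangles of the NonKrupp is safe and gives the Krupp.

Let $n\ge4$. Choose an inclusion-minimal lens, formed by $C$ and $C'$. This lens and its opposite are clean. Apply Lemma~\ref{lem:safe} repeatedly, first to one and then to the other, until neither has an interior vertex. A vertex that leaves a lens moves to an adjacent lens, so the second phase does not disturb the first. Now $C$ and $C'$ are twins.

By induction, safe flips transform $\cA-C'$ into an arrangement of great-pseudocircles. We lift them with Lemma~\ref{lem:lift}. The resulting arrangement $\cA'$ has no digon. Any two other pseudocircles cross $C$ alternately, so the $2(n-2)$ crossings on $C$ repeat with period $n-2$. By Fact~\ref{fact:switch} we can safely move one switch away from the other until the two are $n-2$ edges apart. Then every other pseudocircle separates the switches, and all triples are Krupp.
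\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:connected}]
By Theorem~\ref{thm:safe} it suffices to connect any two arrangements of great-pseudocircles without meeting a digon. For $n=3$ there is only one, so let $n\ge4$. By Ringel's theorem~\cite{Ri}, the corresponding projective arrangements of pseudolines are connected by triangle flips. Each of these amounts to flipping two antipodal triangles on the sphere, one after the other.

In an arrangement of great-pseudocircles every lens is crossed by all the other $n-2\ge2$ curves. So there is no diamond, and the first flip is safe. The second flip ends in an arrangement of great-pseudocircles, which is digon-free.
\end{proof}

\section{Arrangements without Krupp Triangles}\label{sec:nonkrupp}

In this section we prove Theorem~\ref{thm:minimal}. We replace pseudocircles by twisted bundles, a technique that Felsner, Roch and Scheucher~\cite{FRS} used to obtain arrangements with few triangles.

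\subsection{The Construction}

Start with the cyclic arrangement of great circles $C_i$, $i\in\mathbb Z_n$, whose poles form a small regular $n$-gon around the north pole. Each $C_i$ has a \emph{north edge} and a \emph{south edge}, on the cells that contain the north and south pole. Starting from its north edge, $C_i$ meets the other circles in the order $i+1,\dots,i-1$, and after its south edge it meets them in the same order again. For $n\ge4$ there are $2n$ triangles. They are formed by $C_{i-1},C_i,C_{i+1}$ and lie on the north and south edges of $C_i$.

Replace $C_i$ by a thin \emph{bundle} of three parallel curves, and insert the word $s_1s_2$ on three of its edges. These three \emph{twists} are marked by boxes in the crossing sequence:
\[
\boxed{1}\ \ i+1,\dots,i-2\ \ \boxed{2}\ \ i-1,\ i+1\ \ \boxed{3}\ \ i+2,\dots,i-1 .
\]
Twist 1 lies on the north edge. The three curves close up with the word $(s_1s_2)^3$ and form a Krupp. Let $\cT_n$ be the resulting intersecting arrangement.

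Number the curves of a bundle so that curve $j$ crosses the other two in twist $j$, with indices modulo~3. Curves $j$ and $j+1$ cross in the first letter of twist $j$ and in the last letter of twist $j+1$. Call the stretch between these two twists \emph{gap $j$}. Every other bundle crosses a gap at most once. Hence:

\begin{fact}\label{fact:gap}
A curve of another bundle forms a Krupp with curves $j$ and $j+1$ if and only if its bundle crosses gap $j$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Each cell of the cyclic arrangement gains a side for every twist on its boundary. The northern triangle on $C_i$ has twist 1 of bundle $i$ on its boundary, and the southern one has twist 2 of bundle $i+1$. So none of these cells is a triangle or a digon of $\cT_n$.

The cells inside the bundles are quadrangles, except for one triangle at each end of each twist. The triangles bounded by curves $j$ and $j+1$ lie just before twist $j$ and just after twist $j+1$. For $j=1$ their third sides belong to bundle $i-1$. For $j=2$ they belong to bundles $i-2$ and $i+2$. For $j=3$ they belong to bundle $i+1$. In each case these bundles do not cross gap $j$. So $\cT_n$ is digon-free, and by Fact~\ref{fact:gap} all its triangles are NonKrupp.

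For minimality, let $\cB$ be a subarrangement of at least two curves with no digon and no Krupp triangle. Let $I$ be the set of bundles that contribute to $\cB$. From now on we only consider crossings within $\cB$.

No bundle contributes exactly two curves $j,j+1$. If nothing crosses gap $j$, these two bound a digon. Otherwise they bound a Krupp triangle with the first curve that crosses the gap.

Suppose that bundle $i$ contributes all three curves. Each of its gaps is crossed, since otherwise two twists are consecutive and contain a triangle of the bundle's own Krupp. So there is a triangle at each end of each twist, as above. By Fact~\ref{fact:gap}, the bundle that crosses just before twist 1 does not cross gap~1, so it is $i-1$. The bundle that crosses just after twist 1 does not cross gap~3, so it is $i+1$. The bundle that crosses just before twist 2 does not cross gap~2, so it is neither of these. Hence
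\begin{equation}\label{eq:closed}
i-1,\ i+1\in I\qquad\text{and}\qquad |I|\ge4 .
\end{equation}

If $|I|\le3$, it follows that $\cB$ is an arrangement of two or three great circles, which has a digon or a Krupp triangle. So $|I|\ge4$. The circles $C_i$ with $i\in I$ form a cyclic arrangement again. In it, twists 2 and 3 of any bundle are separated from the north edge of that bundle by at least two crossings in each direction. So the only twist that can lie on the northern triangle on $C_i$ is twist 1 of bundle $i$. This triangle is Krupp and cannot be a cell of $\cB$. Hence every bundle in $I$ contributes all three curves. By \eqref{eq:closed} we get $I=\mathbb Z_n$, that is, $\cB=\cT_n$.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} starts at rank 17, while every arrangement of rank 3 has a simplicial cell. We have not tried to optimize the constants. However, the method needs room for a locked triple and several further elements within one mutation, and it does not reach the classical case of pseudoplanes.

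\begin{problem}
What is the smallest rank of a uniform oriented matroid without a mutation? In particular, does every simple arrangement of pseudospheres in $S^3$ have a tetrahedral cell?
\end{problem}

The flip-graph of all intersecting arrangements of $n$ pseudocircles has diameter $\Theta(n^3)$~\cite{AR}. Our proof of Lemma~\ref{lem:safe} may spend many braid moves on removing a single vertex, so it does not give this bound in the digon-free case.

\begin{problem}
Is the diameter of the digon-free flip-graph in $O(n^3)$?
\end{problem}

\small
\begin{thebibliography}{99}

\bibitem{AR} Y.~Alves Radtke, S.~Felsner, J.~Obenaus, S.~Roch, M.~Scheucher, and B.~Vogtenhuber, \emph{Flip graph connectivity for arrangements of pseudolines and pseudocircles}, Proc.\ SODA 2024; arXiv:2310.19711.

\bibitem{BB} A.~Bj\"orner and F.~Brenti, \emph{Combinatorics of Coxeter Groups}, Springer, 2005.

\bibitem{OM} A.~Bj\"orner, M.~Las Vergnas, B.~Sturmfels, N.~White, and G.~M.~Ziegler, \emph{Oriented Matroids}, 2nd ed., Cambridge University Press, 1999.

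\bibitem{BR} J.~Bokowski and H.~Rohlfs, \emph{On a mutation problem for oriented matroids}, European J.\ Combin.\ 22 (2001), 617--626.

\bibitem{FRS} S.~Felsner, S.~Roch, and M.~Scheucher, \emph{Arrangements of pseudocircles: On digons and triangles}, arXiv:2208.12110.

\bibitem{FS} S.~Felsner and M.~Scheucher, \emph{Arrangements of pseudocircles: On circularizability}, Discrete Comput.\ Geom.\ 64 (2020), 776--813. Conjectures are numbered as in arXiv:1712.02149.

\bibitem{GK} Q.~Gu and K.~Knauer, preprint on Las Vergnas' simplex conjecture, 2026. Cited from memory.

\bibitem{LV} M.~Las Vergnas, \emph{Convexity in oriented matroids}, J.\ Combin.\ Theory Ser.~B 29 (1980), 231--243.

\bibitem{LW} J.~Lawrence and L.~Weinberg, \emph{Unions of oriented matroids}, Linear Algebra Appl.\ 41 (1981), 183--200.

\bibitem{Le} F.~Levi, \emph{Die Teilung der projektiven Ebene durch Gerade oder Pseudogerade}, Ber.\ Math.-Phys.\ Kl.\ S\"achs.\ Akad.\ Wiss.\ 78 (1926), 256--267.

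\bibitem{Liu} G.~Liu, \emph{A counterexample to the extension space conjecture for realizable oriented matroids}, J.\ London Math.\ Soc.\ 101 (2020), 175--193.

\bibitem{RG} J.~Richter-Gebert, \emph{Oriented matroids with few mutations}, Discrete Comput.\ Geom.\ 10 (1993), 251--269.

\bibitem{Ri} G.~Ringel, \emph{Teilungen der Ebene durch Geraden oder topologische Geraden}, Math.~Z.\ 64 (1956), 79--102.

\bibitem{RS} J.-P.~Roudneff and B.~Sturmfels, \emph{Simplicial cells in arrangements and mutations of oriented matroids}, Geom.\ Dedicata 27 (1988), 153--170.

\bibitem{Sh} R.~W.~Shannon, \emph{Simplicial cells in arrangements of hyperplanes}, Geom.\ Dedicata 8 (1979), 179--187.

\bibitem{SH} J.~Snoeyink and J.~Hershberger, \emph{Sweeping arrangements of curves}, in Discrete and Computational Geometry, DIMACS Series~6, AMS, 1991, 309--349.

\end{thebibliography}
\end{document}
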